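# On the non-uniqueness of higher-dimensional free boundary minimal catenoids.

Claude

*Autonomous unpublished manuscript*

**Abstract:** Parise & Zhu recently proved that the critical catenoid is the only embedded free boundary minimal annulus in the unit ball of $\mathbb{R}^3$. We show that the corresponding statement for hypersurfaces is false in every dimension $n\geq5$: the unit ball of $\mathbb{R}^{n+1}$ contains embedded free boundary minimal hypersurfaces which are diffeomorphic to $S^{n-1}\times[0,1]$ but are not rotationally symmetric. We obtain $\frac12\sqrt n+\mathrm{O}(\mathrm{Log}(n))$ pairwise non-congruent examples, all embedded by first Steklov eigenfunctions. They lie on global branches which bifurcate from the critical catenoid when the dimension is treated as a real parameter.

## 1 - Introduction.

**1.1 - Topological uniqueness.** Let $B^{n+1}$ be the closed unit ball in $\mathbb{R}^{n+1}$. A compact hypersurface $M^n\subseteq B^{n+1}$ with boundary in $\partial B^{n+1}$ is *free boundary minimal* when its mean curvature vanishes and it meets $\partial B^{n+1}$ orthogonally. The simplest non-flat example is the *critical catenoid* $M_n$, a hypersurface of revolution diffeomorphic to $S^{n-1}\times[0,1]$.

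Fraser & Li [6] conjectured that $M_2$ is the only embedded free boundary minimal annulus in $B^3$. Fraser & Schoen [7] proved this for annuli whose first non-zero Steklov eigenvalue $\sigma_1$ equals $1$. McGrath [12] proved it for annuli symmetric about the coordinate planes, and Kusner & McGrath [11] for antipodally symmetric annuli. The conjecture has now been settled by Parise & Zhu [14] and, independently, by Chodosh & Gianocca (c.f. the introduction of [14]). Embeddedness cannot be dropped (c.f. [5]).

In this paper we ask whether $M_n$ is likewise determined by its topology when $n\geq3$. It is known to be the only non-flat example which is rotationally symmetric [8], or even locally conformally flat [16], and the $\mathrm{O}(p)\times\mathrm{O}(q)$-invariant examples of Freidin, Gulian & McGrath [8] have other topological types. To our knowledge, the question has been open for every $n\geq3$. We prove

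**Theorem I**

*For every $n\geq5$, there exists a smooth, embedded, free boundary minimal hypersurface in $B^{n+1}$ which is diffeomorphic to $S^{n-1}\times[0,1]$ and is not congruent to the critical catenoid. The number of congruence classes of such hypersurfaces is at least*
$$\tfrac12\sqrt n-C\,\mathrm{Log}(n),\tag{1.1}$$
*where $C$ is a universal constant.*

This may be compared with Hsiang's discovery [9] that the uniqueness of the minimal $2$-sphere in $S^3$ does not persist in higher dimensions. We do not decide the cases $n=3$ and $n=4$.

**1.2 - Steklov eigenvalues.** Our examples come from the unstable directions of $M_n$ found by Smith, Stern, Tran & Zhou [19]. For $m\geq1$, consider a Jacobi field $f$ over $M_n$ which is even about the neck and whose angular part is a spherical harmonic of order $m$. Along the boundary it satisfies
$$\partial_\eta f=\Lambda(n,m)f,\tag{1.2}$$
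where $\eta$ is the outward unit conormal. The number $\Lambda(n,m)$, written $\Lambda_0(n,m)$ in [19], is a Steklov eigenvalue of the Jacobi operator. It increases with $m$, and the mode is unstable exactly when it is less than $1$. Theorem 3.6.4 of [19] gives
$$\#\{m\geq1\ |\ \Lambda(n,m)<1\}=\sqrt n+\mathrm{O}(\mathrm{Log}(n)).\tag{1.3}$$

Let $G:=\mathrm{O}(n-1)\times\mathbb{Z}_2\times\mathbb{Z}_2$ act on $\mathbb{R}^{n-1}\times\mathbb{R}\times\mathbb{R}$. We show that each unstable mode of positive even order produces a new hypersurface.

**Theorem II**

*Let $n\geq3$ and $k\geq1$ be integers with $\Lambda(n,2k)<1$. There exists a smooth, embedded, $G$-invariant, free boundary minimal hypersurface $M_{n,k}\subseteq B^{n+1}$, diffeomorphic to $S^{n-1}\times[0,1]$, with $\sigma_1(M_{n,k})=1$. For fixed $n$, these hypersurfaces are congruent neither to one another nor to $M_n$.*

Here $\sigma_1$ refers to the Steklov problem of the Laplacian. Thus the characterisations of [7], [11] and [12] also fail in these dimensions. Theorem II is proven in Section 5.

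**1.3 - Non-integer dimensions.** In [19], the dimension is allowed to take real values in order to derive asymptotic formulae. We use it instead as a bifurcation parameter. The points of bifurcation are described by the following result, proven in Section 3.1.

**Theorem III**

*For each integer $m\geq2$, the function $n\mapsto\Lambda(n,m)-1$, defined for real $n\geq2$, is positive at $n=2$ and has strictly negative derivative wherever it vanishes. In particular, it vanishes at most once. Furthermore, $\Lambda(n,2)<1$ for all $n\geq5$.*

Theorem I follows from Theorems II and III together with (1.3). According to the numerical tables of [19], which our proofs do not use, Theorem II gives two examples from $n=22$, three from $n=51$ and four from $n=91$.

The quotient by $G$ of the hypersurface we seek is a quadrilateral in $\mathbb{R}^3$, solving an equation that makes sense for real $n$. A branch of solutions leaves the catenoid where $\Lambda(n,2k)=1$. Along this branch, three Jacobi fields remain positive and a fourth has exactly $k$ nodal domains (Section 2). On one half of the branch, these properties yield a priori estimates (Section 4). This half can neither return to the catenoid nor, by McGrath's theorem, reach $n=2$. It must therefore pass through all larger dimensions.

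**1.4 - Sources of the methods.** The reduction to the orbit space is that of Hsiang & Lawson [10]. The use of nodal properties to control global branches goes back to Rabinowitz [15]. Bettiol & Piccione [1] applied it to minimal spheres in ellipsoids of revolution, where the reduced equation is an ordinary differential equation. Our logarithmic cut-off arguments are of the kind used in [6], and the proof that $\sigma_1=1$ adapts the nodal argument of [3] and [12].

## 2 - The geometric framework.

**2.1 - The reduced equation.** Let $a\geq0$ be real and denote $n:=a+2$. For a surface $\Sigma$ in the octant $\{x_1,x_2,x_3\geq0\}$ with unit normal $\nu$, denote $A:=D\nu$, $H:=\mathrm{Tr}(A)$ and $\kappa:=\nu_1/x_1$. We study the equation
$$H+a\kappa=0.\tag{2.1}$$
When $n\geq3$ is an integer, this says that the hypersurface
$$M(\Sigma):=\{(z,x_2,x_3)\in\mathbb{R}^{n-1}\times\mathbb{R}^2\ |\ (|z|,|x_2|,|x_3|)\in\Sigma\}$$
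is minimal.

Let $R:=[0,\pi/2]^2$. We introduce coordinates $(\varphi,\psi,t)\in R\times\mathbb{R}$ by
$$x=e^{-s}(\mathrm{sech}\,\tau\cos\varphi,\ \mathrm{sech}\,\tau\sin\varphi,\ \tanh\tau),\qquad(s,\tau)=e^t(\cos\psi,\sin\psi).\tag{2.2}$$
They cover the octant of $B^3$, except for the $x_3$-axis and the circle $\{x_3=0,|x|=1\}$. The Euclidean metric is $e^{-2s}(ds^2+\mathrm{sech}^2\tau\,(d\tau^2+d\varphi^2))$.

Fix $\alpha\in\,]0,1[$, and let $X$ be the space of functions in $C^{2,\alpha}(R)$ with vanishing normal derivative along all four sides. For $u\in X$, let $\Sigma$ be the graph $\{t=u\}$, which we identify with $R$. Its sides are
$$\Gamma_0:=\{\psi=\pi/2\},\quad\Gamma_1:=\{\varphi=\pi/2\},\quad\Gamma_2:=\{\varphi=0\},\quad\Gamma_3:=\{\psi=0\}.$$
It meets the unit sphere orthogonally along $\Gamma_0$ and, for $i=1,2,3$, the plane $\{x_i=0\}$ orthogonally along $\Gamma_i$. We will freely reflect $\Sigma$ across $\Gamma_2$ and $\Gamma_3$, so that these sides may be treated as interior curves.

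We orient $\nu$ so that $W:=-\langle\partial_t,\nu\rangle>0$. Then $\langle\nu,\partial_\varphi\rangle=Wu_\varphi$ and $\langle\nu,\partial_\psi\rangle=Wu_\psi$. Writing $\varrho^2:=x_1^2+x_2^2$ and letting $g$ be the induced metric, we have
$$F(a,u):=\frac{H+a\kappa}{W}=g^{ij}u_{ij}-\frac{a\tan\varphi}{\varrho^2}u_\varphi+E(a,\varphi,\psi,u,Du),\tag{2.3}$$
where $E$ is smooth. Moreover, $g_{12}=u_\varphi\langle\partial_t,\partial_\psi+u_\psi\partial_t\rangle$ vanishes along $\partial R$. Since $u\mapsto u_\varphi\tan\varphi$ is bounded from $X$ to $C^\alpha(R)$, the map $F:\mathbb{R}\times X\to C^\alpha(R)$ is smooth. By Theorem A.0.1, $D_uF$ is Fredholm of index zero whenever $a\geq0$.

A *solution* will mean a zero $(a,u)$ of $F$ with $a\geq0$. Solutions are smooth away from $\Gamma_1$ and analytic in the interior. When $n\geq3$ is an integer, $M(\Sigma)$ is a $C^2$ graph over $S^{n-1}\times[-\pi/2,\pi/2]$. By elliptic regularity, it is then a smooth, embedded, free boundary minimal hypersurface.

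**2.2 - Jacobi fields.** Consider a solution. Let $\mu$ denote area, or length, weighted by $x_1^a$, and define
$$\Delta_af:=\Delta f+\frac{a}{x_1}\langle\nabla x_1,\nabla f\rangle,\qquad P:=|A|^2+a\kappa^2.$$
The operator $\Delta_a$ is symmetric with respect to $\mu$. From $\Delta x=-H\nu$, $\Delta\nu=\nabla H-|A|^2\nu$ and (2.1), we obtain
$$\Delta_ax_i=\frac{a\delta_{1i}}{x_1},\qquad\Delta_a\nu_i=-P\nu_i+\frac{a\delta_{1i}\nu_1}{x_1^2},\qquad\Delta_a|x|^2=2n.\tag{2.4}$$
Dilatations and rotations give the functions
$$\zeta:=\langle x,\nu\rangle,\qquad r_1:=x_3\nu_1-x_1\nu_3,\qquad r_2:=x_3\nu_2-x_2\nu_3,\qquad r:=x_1\nu_2-x_2\nu_1.$$
By (2.4) and the product rule, each of these functions, and each $\nu_i$, solves $\Delta_af=qf$, where
$$q=-P\ \text{ for }\zeta,\nu_2,\nu_3,r_2,\qquad\text{and}\qquad q=\frac{a}{x_1^2}-P\ \text{ for }\nu_1,r_1,r.\tag{2.5}$$
Each is even or odd about each coordinate plane, and so satisfies a Neumann or Dirichlet condition on $\Gamma_1$, $\Gamma_2$ and $\Gamma_3$. Along $\Gamma_0$, the conormal $\eta=x$ is a principal direction. Hence $\zeta=0$ there, whilst $x_i$, $r_1$, $r_2$ and $r$ satisfy the Robin condition $\partial_\eta f=f$.

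Since $x=-\partial_s$ and $\partial_t=s\partial_s+\tau\partial_\tau$, we have, along $\Sigma$,
$$r=Wu_\varphi,\qquad\zeta=We^{-2u}\,\partial_\psi(\tau|_\Sigma),\qquad W=s\zeta+\frac{\tau}{|x|}(x_1r_1+x_2r_2).\tag{2.16}$$
In particular, $\zeta=|x|$ at both ends of $\Gamma_3$, $r_1=1$ at $\Gamma_0\cap\Gamma_2$, and $r_2=1$ at $\Gamma_0\cap\Gamma_1$. We call a solution *admissible* when
$$\zeta,\ r_1,\ r_2\geq0.$$
By the strong maximum principle, these three functions are then positive in the interior.

**Lemma 2.2.1**

*Consider an admissible solution. Let $h$ be one of $x_1,x_2,x_3,\zeta,r_1$, and write $\Delta_ah=qh$. Let $v$ be a Lipschitz function vanishing on $\Gamma_1$, $\Gamma_2$, $\Gamma_3$, $\Gamma_0$ or $\Gamma_1\cup\Gamma_3$ respectively. Then*
$$\int_\Sigma(|\nabla v|^2+qv^2)d\mu-\int_{\Gamma_0}v^2d\mu\geq\int_\Sigma h^2|\nabla(v/h)|^2d\mu.$$

**Proof:** Multiplying the equation of $h$ by $v^2/(h+\delta)$ and integrating by parts gives
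$$\int_\Sigma\Big(|\nabla v|^2+\frac{qhv^2}{h+\delta}\Big)d\mu-\int_{\Gamma_0}\frac{hv^2}{h+\delta}d\mu=\int_\Sigma\Big|\nabla v-\frac{v\nabla h}{h+\delta}\Big|^2d\mu.$$
Let $\delta\to0$, using dominated convergence on the left and Fatou's lemma on the right. □

A *nodal domain* of $f$ is a component $\Omega$ of $\{f\neq0\}$ in the closed quadrilateral $\Sigma$. When $f$ is one of the functions in (2.5), the function $v:=f1_\Omega$ is Lipschitz and
$$\int_\Sigma(|\nabla v|^2+qv^2)d\mu=\int_{\Gamma_0}v\,\partial_\eta f\,d\mu.\tag{2.17}$$

**Lemma 2.2.2**

*For an admissible solution, every nodal domain of $\nu_1$, $\nu_3$ or $r$ meets $\Gamma_0$, and every nodal domain of $r$ meets $\Gamma_3$.*

**Proof:** If $\Omega$ misses $\Gamma_0$, then (2.17) and Lemma 2.2.1 show that $v$ is a multiple of $\zeta$. Since $v$ vanishes at $\Gamma_1\cap\Gamma_3$ and $\zeta$ does not, this is absurd. If a nodal domain of $r$ misses $\Gamma_3$, then $v$ is likewise a multiple of $r_1$, and we get a contradiction at $\Gamma_0\cap\Gamma_2$. □

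**Lemma 2.2.3**

*For an admissible solution, $\nu_1\geq0$ and $\nu_3\leq0$. Furthermore, $x_1$ is monotone along $\Gamma_0$, and this side has length at most $\pi$.*

**Proof:** Parametrise $\Gamma_0$ by arclength from $\Gamma_1$ to $\Gamma_2$. Its tangent is $\pm x\times\nu$, so $x_1'=\pm r_2$ with a fixed sign. As $x_1$ starts at $0$, we have $x_1'=r_2\geq0$. The principal curvature in the direction $\eta$ is $\partial_\eta\zeta\leq0$. If $k_0$ is the other principal curvature, then $\nu_1'=k_0x_1'$, and (2.1) gives
$$(x_1^a\nu_1)'=x_1^a(k_0+a\kappa)x_1'=-x_1^a(\partial_\eta\zeta)r_2\geq0.$$
Thus $\nu_1\geq0$ on $\Gamma_0$. Since $x_1r_1+x_2r_2=x_3\zeta-|x|^2\nu_3$, we also have $\nu_3\leq0$ on $\Gamma_0$. Both inequalities extend to $\Sigma$ by Lemma 2.2.2.

Finally, $x_2x_3'-x_3x_2'=\pm\nu_1$ has constant sign. Both spherical coordinates about the $x_1$-axis are therefore monotone along $\Gamma_0$, and each varies by at most $\pi/2$. □

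**2.3 - Nodal domains.** A *cross-cut* is a simple arc joining an interior point of $\Gamma_3$ to an interior point of $\Gamma_0$ through the interior of $R$. Disjoint cross-cuts are ordered from $\Gamma_2$ to $\Gamma_1$. We say that a continuous function has *type* $(k,\pm)$ when

(1) its zero set has measure zero;

(2) it has exactly $k$ nodal domains, each of which contains a cross-cut; and

(3) its signs on these cross-cuts alternate, the sign nearest to $\Gamma_1$ being $\pm$.

A nodal domain cannot cross the cross-cut of another. In particular, a function of type $(k,+)$ is non-negative near $\Gamma_1$. In this section, we prove

**Theorem 2.3.1**

*Let $(a,u)$ be an admissible solution, and let $(a_j,u_j)$ be solutions converging to it in $\mathbb{R}\times X$.*

*(1) Either $r\equiv0$, or $r$ has type $(k,\pm)$ for some $k\geq1$.*

*(2) For large $j$, $(a_j,u_j)$ is admissible.*

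*(3) If positive multiples of the functions $r$ of $(a_j,u_j)$ converge uniformly to a function of type $(k,\pm)$, then they have the same type for large $j$.*

We first show that nodal domains cannot be small.

**Lemma 2.3.2**

*Over any bounded set of solutions, the nodal domains of $\zeta$, $r_1$, $r_2$ and $r$ have Lebesgue measure in $R$ bounded below by a positive constant.*

**Proof:** Denote $\xi:=\pi/2-\varphi$. Then $\mu$ is uniformly comparable to $\xi^ad\xi d\psi$, and we integrate against the latter. Integrating along the lines of constant $\xi$ gives $\int_{\Gamma_0}v^2\leq C\int(v^2+|v||Dv|)$. Since $P$ is bounded, (2.17) yields $\int|Dv|^2\leq C\int v^2$.

For small $\delta$, compare $v(\xi,\psi)$ with $v(\xi+\delta,\psi)$. As the weight is non-decreasing,
$$\int_{\xi<\delta}v^2\leq2\int_{\xi>\delta}v^2+2\delta^2\int|Dv|^2.$$
Fixing $\delta$ small, we get $\int v^2\leq6\int_{\xi>\delta}v^2$. On $\{\xi>\delta\}$ the weight is bounded below, so the inequalities of Hölder and Sobolev give $\int_{\xi>\delta}v^2\leq C|\Omega|^{1/2}\int v^2$. The result follows. □

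**Proof of Theorem 2.3.1:** (1) If $r\not\equiv0$, its zero set has measure zero by analyticity. By Lemmas 2.3.2 and 2.2.2, it has finitely many nodal domains, each containing a cross-cut. The region between two consecutive cross-cuts meets no third nodal domain. If the two signs agreed, then $r$ would have one sign and an interior zero in this region, contradicting the strong maximum principle.

(2) The functions $\zeta$, $r_1$ and $r_2$ converge uniformly to functions which are positive in the interior. The measure of the set where they are negative thus tends to zero, and by Lemma 2.3.2 this set is eventually empty.

(3) In each nodal domain of the limit, choose a compact connected set $K_i$ containing its cross-cut, so that the complement of $\bigcup K_i$ has small measure. For large $j$, $r$ has the sign of the limit on each $K_i$. As the signs alternate, distinct $K_i$ lie in distinct nodal domains. By Lemma 2.3.2 there are no others. □

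From now on, $Z_k$ denotes the set of admissible solutions for which $r$ has type $(k,+)$. By Theorem 2.3.1, it is open in the set of solutions, and any solution in its closure either lies in $Z_k$ or has $r\equiv0$.

## 3 - The continuous family of catenoids.

**3.1 - Dependence on the dimension.** Denote $\beta:=1/(n-1)\in\,]0,1]$. A solution with $r\equiv0$ is a surface of revolution whose profile leaves $\{x_3=0\}$ orthogonally. By uniqueness for ordinary differential equations, this profile is, up to scale,
$$\varrho=\sec^\beta\omega,\qquad x_3=\beta\varrho I(\omega),\qquad I(\omega):=\int_0^\omega\Big(\frac{\cos\omega}{\cos\theta}\Big)^\beta d\theta,\tag{3.1}$$
with normal $(\cos\omega,-\sin\omega)$. The function
$$\zeta\sec\omega=\varrho-x_3\tan\omega=\varrho I'$$
has derivative $-x_3\sec^2\omega$ and decreases from $1$ to $-\infty$. It therefore has a unique zero $\omega_*$. This is where $I$ attains its maximum $I_*$, and
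$$\cot\omega_*=\beta I_*.\tag{3.2}$$
Thus, for each $a\geq0$, there is exactly one solution $(a,u_a)$ with $r\equiv0$. It is indeed a graph, since $s$ decreases and $\tau$ increases along the profile. It is admissible and depends smoothly on $a$.

In the $m$'th harmonic mode, the Jacobi equation is
$$y''-\beta\tan\omega\,y'+\big(1+\beta-\beta^2m(m+n-2)\sec^2\omega\big)y=0.$$
Let $y_m$ be the solution with $y_m(0)=1$ and $y_m'(0)=0$, so that $y_0=\zeta$. As in [19], Sturm comparison shows that, for $m\geq1$, $y_m$ is positive on $[0,\omega_*]$ and $\Lambda(n,m)$ increases strictly with $m$. Writing $y_m=\varrho\chi$, we obtain
$$(\varrho\chi')'=\varrho V\chi,\qquad V:=(m-1)\beta(1+m\beta)\sec^2\omega-1-\beta,\tag{3.3}$$
and
$$\Lambda(n,m)=1+I_*\frac{\chi'(\omega_*)}{\chi(\omega_*)}.\tag{3.4}$$
From (3.2) and the identity $(\varrho\tan\omega)'=\varrho((1+\beta)\sec^2\omega-\beta)$, we also have
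$$\int_0^{\omega_*}\varrho=\frac{\varrho(\omega_*)\cot\omega_*}{\beta},\qquad\int_0^{\omega_*}\varrho\sec^2\omega=\frac{\varrho(\omega_*)\cot\omega_*\sec^2\omega_*}{1+\beta}.\tag{3.5}$$

When $n=m=2$, we have $\chi=\sec\omega$. Hence $\Lambda(2,m)\geq\Lambda(2,2)=2$ for all $m\geq2$. Theorem III now follows from the next two lemmas.

**Lemma 3.1.1**

*If $m\geq2$ and $\Lambda(n,m)=1$, then $\partial_n\Lambda(n,m)<0$.*

**Proof:** By (3.4), $\Lambda-1$ is a positive multiple of
$$D(\beta):=(\varrho\chi\chi')(\omega_*)=\int_0^{\omega_*}\varrho(\chi'^2+V\chi^2).$$
We must show that $D'>0$ wherever $D=0$. At such a point $\int\varrho V\chi=0$. Since $V$ is increasing, it follows that $V(\omega_*)>0$ and $\chi'\leq0$. The variation of $\chi$ contributes to $D'$ only a boundary term, which vanishes. Thus
$$D'=\int_0^{\omega_*}\mathrm{Log}(\sec\omega)(\varrho\chi\chi')'+\int_0^{\omega_*}\varrho V_\beta\chi^2+\frac{d\omega_*}{d\beta}(\varrho V\chi^2)(\omega_*).$$
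The first term equals $-\int\varrho\chi\chi'\tan\omega\geq0$. In the second, $V_\beta=(m-1)(1+2m\beta)\sec^2\omega-1$ is positive and $\chi\geq\chi(\omega_*)$. For the third, $I_*$ is non-increasing in $\beta$, so (3.2) gives $d\omega_*/d\beta\geq-\sin\omega_*\cos\omega_*/\beta$. Using (3.5), we obtain $D'\geq(\varrho\chi^2\cot\omega)(\omega_*)\,\Theta$, where
$$\Theta:=\frac{(m-1)\beta(m-1-m\beta)}{1+\beta}\sec^2\omega_*+(m-1)(1+m\beta)-\frac{1+\beta}{\beta}\cos^2\omega_*+1.$$

If $\beta\leq1/2$, the first term is non-negative and the next two add up to $V(\omega_*)\cos^2\omega_*/\beta>0$. Hence $\Theta>0$.

Suppose that $\beta>1/2$. Since $I(\omega)\leq\omega$, (3.2) gives $\omega_*>\pi/4$, so the third term exceeds $-3/2$. Since $I_*\geq I(\pi/4)>1/2$, we have $\sec^2\omega_*\leq1+4/\beta^2$. Moreover, $m-1-m\beta\geq1-2\beta\geq-\beta^2$. The first two terms therefore add up to at least
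$$(m-1)\Big(1+2\beta-\frac{\beta(\beta^2+4)}{1+\beta}\Big)=(m-1)\Big(\frac12+\frac{(1-\beta)(\beta^2-\beta+\frac12)}{1+\beta}\Big)\geq\frac12.$$
Again $\Theta>0$. □

**Lemma 3.1.2**

$$\Lambda(5,2)<1.$$

**Proof:** By (3.3), $(\varrho\chi'/\chi)'\leq\varrho V$, so it suffices to show that $\int\varrho V<0$. With $\beta=1/4$, (3.2) and (3.5) show that this integral is a positive multiple of $\frac3{10}(1+16/I_*^2)-5$. It is thus negative when $I_*^2>48/47$.

Since $\mathrm{Log}(\sec\theta)\geq\theta^2/2+\theta^4/12$, we have $\sec^{1/4}\theta\geq1+\theta^2/8+11\theta^4/384$. The integral of this polynomial over $[0,1.3]$ exceeds $1.412$, and $\cos(1.3)>0.267>0.718^4$. Hence $I_*\geq I(1.3)>1.013$, and $1.013^2>48/47$. □

**3.2 - Local bifurcation.** Suppose that $\Lambda(a_k+2,2k)=1$. By Theorem III, $a_k$ is positive and unique. Denote $p_k:=(a_k,u_{a_k})$.

**Theorem 3.2.1**

*(1) Near $p_k$, the set $Z_k$ is a smooth arc $\{p(\epsilon)\ |\ 0<\epsilon<\epsilon_0\}$ issuing from $p(0)=p_k$. There is a smooth real-valued function $\ell$ with $\ell(p(\epsilon))=\epsilon$ such that $(F,\ell)$ is a local diffeomorphism at every point of this arc.*

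*(2) The closure of $Z_k$ is $Z_k\cup\{p_k\}$.*

**Proof:** Denote $L_a:=D_uF(a,u_a)$. A variation $w$ of $u$ has normal speed $-Ww$, so that
$$L_aw=W^{-1}(\Delta_a+P)(Ww).$$
By (2.16), $W$ satisfies the Robin condition. Thus $w\in X$ exactly when $Ww$ satisfies the Robin condition on $\Gamma_0$ and the Neumann condition on the other sides.

The angular part of $\Delta_a$ is $\cos^{-a}\varphi\,\partial_\varphi(\cos^a\varphi\,\partial_\varphi)$. It has the complete system of Neumann eigenfunctions $C_m(\sin\varphi)$, for $m$ even, with eigenvalues $-m(m+a)$, where $C_m$ is the monic Gegenbauer polynomial. Denote
$$f_{a,l}:=y_{2l}(\omega)C_{2l}(\sin\varphi),\qquad w_{a,l}:=f_{a,l}/W.$$
Since $y_0$ has a simple zero at $\omega_*$, it does not satisfy the Robin condition. Hence $L_a$ has non-trivial kernel only when $\Lambda(a+2,2l)=1$ for some $l\geq1$, and the kernel is then spanned by $w_{a,l}$. The odd polynomial $C_{2l}'$ has $2l-1$ simple zeroes in $]-1,1[$, so $W\partial_\varphi w_{a,l}$ has type $(l,+)$.

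By Green's formula, for all $w\in X$,
$$\int_\Sigma f_{a,k}W\,L_aw\,d\mu=(1-\Lambda(a+2,2k))\int_{\Gamma_0}f_{a,k}Ww\,d\mu.$$
At $a=a_k$, this identifies the image of $L_{a_k}$. Taking $w:=w_{a_k,k}$, differentiating in $a$ and using Lemma 3.1.1, we see that $(\partial_aL_a)w$ does not lie in this image.

The theorem of Crandall & Rabinowitz [4] therefore applies. Choose $\lambda\in X^*$ with $\lambda(w)=1$, and set $\ell(a,u):=\lambda(u-u_a)$. Near $p_k$, the solutions other than the $(a,u_a)$ form a smooth curve
$$p(\epsilon)=\big(a(\epsilon),\ u_{a(\epsilon)}+\epsilon(w+z(\epsilon))\big),\qquad z(\epsilon)\in\mathrm{Ker}(\lambda),\quad z(0)=0.$$
The derivative of $\epsilon^{-1}F(a,u_a+\epsilon(w+z))$ with respect to $(a,z)$ is invertible for small $\epsilon$, so $(F,\ell)$ is a local diffeomorphism at $p(\epsilon)$ for $\epsilon\neq0$. Along the curve, $r/\epsilon\to W\partial_\varphi w$. By Theorem 2.3.1, for small $\epsilon$, $p(\epsilon)\in Z_k$ if and only if $\epsilon>0$. This proves (1).

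For (2), suppose that $(b_j,v_j)\in Z_k$ converges to some $(a,u_a)$. Let $w_j$ be $v_j-u_{b_j}$, normalised in $X$. Then $L_aw_j\to0$. Since $L_a$ is Fredholm, a subsequence converges to a non-zero element of the kernel, that is, to a multiple of some $w_{a,l}$. By Theorem 2.3.1 (3), $l=k$, and so $a=a_k$. □

## 4 - A priori estimates.

**4.1 - Estimates away from the axis.** Fix $\bar a>0$. Let $\mathcal{C}$ be the set of admissible solutions with $0\leq a\leq\bar a$ such that $r\geq0$ near $\Gamma_1$. Since $r/x_1=\nu_2-x_2\kappa$, these satisfy
$$\kappa\leq1/x_2\quad\text{along }\Gamma_1.\tag{4.1}$$
This inequality is what distinguishes our half of the branch from the other. We prove

**Theorem 4.1.1**

*$\mathcal{C}$ is relatively compact in $\mathbb{R}\times X$.*

The proof is completed in Section 4.3. Until then, $\Sigma$ is an element of $\mathcal{C}$, and $c$ and $C$ denote positive constants depending only on $\bar a$.

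Integrating $\Delta_a|x|^2=2n$ over $\Sigma$ and over balls about the origin, and using Lemma 2.2.3, we obtain
$$n\mu(\Sigma)=\mu(\Gamma_0)\leq\pi,\qquad\mu(\Sigma\cap B_\rho(0))\leq\rho^n\mu(\Sigma).\tag{4.2}$$
On $\{x_1>1/2\}$, the area and mean curvature of $\Sigma$ are thus bounded. Reflecting in the planes and inverting in the unit sphere gives a $C^{1,1}$ surface without boundary near $e_1$, for which they remain bounded. The usual monotonicity formula then yields
$$\mu(\Sigma\cap B_\rho(e_1))\leq C\rho^2.\tag{4.3}$$
Let $\theta_\delta$ be the function equal to $0$ on $[0,\delta]$, equal to $1$ beyond $\sqrt\delta$, and affine in the logarithm in between. By (4.2) and (4.3),
$$\int_\Sigma|\nabla\theta_\delta(|x|)|^2d\mu\leq\frac{C\mu(\Sigma)}{|\mathrm{Log}(\delta)|},\qquad\int_\Sigma|\nabla\theta_\delta(|x-e_1|)|^2d\mu\leq\frac{C}{|\mathrm{Log}(\delta)|}.\tag{4.4}$$

**Lemma 4.1.2**

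*For all $p\in\Gamma_3$, the intrinsic distance from $p$ to $\Gamma_0$ is at least $c\,x_1(p)$.*

**Proof:** Otherwise there are surfaces $\Sigma_j$ with cross-cuts $\gamma_j$, starting at $p_j\in\Gamma_3$, of length $l_j=\mathrm{o}(x_1(p_j))$. We may suppose that $p_j\to p$, where $|p|=1$. Let $\Omega_j$ be the part of $\Sigma_j$ between $\gamma_j$ and $\Gamma_1$.

Suppose first that $x_2(p)>0$. The field $x_2\nabla x_3-x_3\nabla x_2$ has norm at most $1$, is divergence free with respect to $\mu$, and has no flux through $\Gamma_0$ or $\Gamma_1$. Hence
$$\int_{\Gamma_3\cap\Omega_j}x_2\,d\mu\leq\mu(\gamma_j)\leq l_j(2x_1(p_j))^{a_j}.$$
As $\Gamma_3\cap\Omega_j$ joins $p_j$ to $\{x_1=0\}$, the left side is at least a fixed multiple of $x_1(p_j)^{a_j+1}$. This is absurd.

Suppose now that $p=e_1$. Fix a small $\delta$. Let $v$ equal $\theta_\delta(|x-e_1|)$ on $\Omega_j$ and $0$ elsewhere. For large $j$, this function is Lipschitz and vanishes on $\Gamma_2$. It equals $1$ along an arc of $\Gamma_0$ on which $x_1$ runs from $0$ to $1/2$. Lemma 2.2.1 with $h=x_2$ then gives $\int|\nabla v|^2d\mu\geq c$, contradicting (4.4). □

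**Lemma 4.1.3**

$$x_1|A|\leq C.$$

**Proof:** Otherwise, choose $p_j\in\Sigma_j$ maximising $x_1|A|$, with maxima tending to infinity, and rescale about $p_j$ by $|A|(p_j)$. On intrinsic balls of fixed radius, $|A|\leq1+\mathrm{o}(1)$ and $H\to0$ in $C^1$. By the Schauder estimates, a subsequence of the reflected surfaces converges in $C^2$ to a complete, connected minimal surface with $|A|=1$ at its base point. The limit either has no boundary or meets a plane orthogonally.

In the first case, $\zeta\geq0$ gives $\langle\nu,e\rangle\geq0$, where $e:=\lim p_j/|p_j|$.

In the second case, $\Gamma_3$ escapes to infinity by Lemma 4.1.2. Then $r_1\geq0$ gives $\langle\nu,e\rangle\geq0$, where $e$ is the limiting direction of $(x_3,0,-x_1)$ at $p_j$. This vector is parallel to the boundary plane, so the inequality persists after reflection in that plane.

In both cases we obtain a complete, non-flat minimal surface in $\mathbb{R}^3$ whose Gauss image lies in a hemisphere. This contradicts Osserman's theorem [13] that the Gauss image of such a surface is dense. □

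**4.2 - Estimates near the axis.** We first keep $\Gamma_1$ away from the origin.

**Lemma 4.2.1**

*Along $\Gamma_1$, oriented from $\Gamma_3$ to $\Gamma_0$, the functions $x_2$ and $x_3$ are non-decreasing, and $x_2\geq c$.*

**Proof:** The tangent to $\Gamma_1$ is $(0,-\nu_3,\nu_2)$, and $x_2\nu_2=\zeta-x_3\nu_3$ along this side. Monotonicity follows from Lemma 2.2.3.

The tangent to $\Gamma_3$, oriented towards $\Gamma_1$, is $(-\nu_2,\nu_1,0)$. Thus $x_2$ attains its maximum over $\Gamma_3$ at $\Gamma_1\cap\Gamma_3$, and it suffices to bound this maximum below.

If $\Gamma_3\subseteq B_\delta(0)$, then Lemma 2.2.1 with $h=x_3$ and $v=\theta_\delta(|x|)$, together with (4.2) and (4.4), gives $n\leq C/|\mathrm{Log}(\delta)|$. Hence one of $x_1$ and $x_2$ exceeds $c$ somewhere on $\Gamma_3$. If it is $x_1$, consider the point of $\Gamma_3$ where $x_1$ is greatest. The curve is tangent to $e_2$ there, and has bounded curvature nearby by Lemma 4.1.3. So $x_2$ varies by a definite amount, as desired. □

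Let $d$ denote intrinsic distance to $\Gamma_1$.

**Lemma 4.2.2**

*$|A|\leq C$ over $\{d\leq c\}$.*

**Proof:** Let $\rho\leq1$ be the largest number such that $|A|\leq1/\rho$ on $\{d\leq\rho\}$. Suppose that $\rho_j\to0$ along some sequence, and rescale by $1/\rho_j$. Then $|A|\leq1$ on $\{d\leq1\}$, with equality at some point $p_j$. Before rescaling, $|\nabla\zeta|\leq|A|$, and $\zeta$ falls from at least $c$ to $0$ along $\Gamma_1$. The rescaled side $\Gamma_1$ therefore has length at least $c$.

We first extract a limit. The sides of $\Sigma$ are geodesic or convex and meet at right angles. Shortest paths from $\Gamma_1$ are thus geodesics leaving in the direction $e_1$, and so $x_1\geq\sin(d)$ on $\{d\leq1\}$. Near points of this set at a definite distance from $\Gamma_1$, Lemma 4.1.3 and the classical Schauder theory give uniform $C^{2,\alpha}$ estimates.

Near $\Gamma_1$, we use the rescaled coordinates $(\varphi,s,\tau)$, which are uniformly regular by Lemma 4.2.1. The surface is locally a graph over $(\varphi,s)$ or $(\varphi,\tau)$, bounded in $C^2$, with Neumann conditions on the sides that it meets. Its equation has the same form as (2.3), so Theorem A.0.1 gives $C^{2,\alpha}$ estimates here too.

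After translation, a neighbourhood of a shortest path from $p_j$ to $\Gamma_1$ therefore subconverges in $C^2$ to a connected, non-flat solution $N$ of (2.1), containing an arc of $\Gamma_1$. It satisfies $\nu_1\geq0$. By (4.1) and Lemma 4.2.1, it also satisfies $\kappa=0$ along $\Gamma_1$.

We claim that $\nu_1\equiv0$ on $N$. If not, then $\nu_1>0$ at interior points, by the strong maximum principle. Choose $p\in\Gamma_1$ away from the other sides, and denote $h:=\epsilon^2-|x-p|^2+Kx_1^2$. By (2.4),
$$\Big(\Delta_a-\frac{a}{x_1^2}\Big)(x_1h)=x_1\big(6K|\nabla x_1|^2+2Ka-2n-4+4\kappa\langle x-p,\nu\rangle\big).$$
For $K$ large, this is non-negative in a neighbourhood $U$ of $p$. For $\epsilon$ small, $\{h\geq0,\ x_1\leq\epsilon\}$ is a compact subset of $U$, and $\nu_1\geq\delta x_1h$ on its boundary for some $\delta>0$. Since $(\Delta_a-a/x_1^2)\nu_1\leq0$, the same inequality holds inside. Thus $\kappa(p)\geq\delta\epsilon^2>0$, which is absurd.

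It follows that $e_1$ is tangent to $N$, that $Ae_1=0$ and that $H=0$. Hence $N$ is flat, a contradiction. □

**Lemma 4.2.3**

*There exists $c_0>0$, depending only on $\bar a$, such that $|u|+|Du|+|A|\leq C$ over $\{\varphi\geq\pi/2-c_0\}$, and $x_1\geq c|x|$ over the rest of $\Sigma$.*

**Proof:** The curve $\Gamma_1$ has bounded curvature, and $\zeta$ and $r_2$ are uniformly Lipschitz along it. At its initial point, $r_2=0$ and $x_3$ has unit derivative. At its final point, $\zeta=0$ and $|x|$ has unit derivative. Since $x_3$ and $|x|$ are monotone, it follows that $\tau\geq cr_2$ and $s\geq c\zeta$ along $\Gamma_1$.

On this side $\zeta^2+r_2^2=|x|^2\geq c$. Hence $e^u\geq c$ and, by (2.16), $W\geq c$. Since $x_2\geq c$, $u$ is also bounded above. By Lemma 4.2.2, these bounds persist on $\{d\leq c\}$. On this set $Du$ is then bounded, so it contains a strip $\{\varphi\geq\pi/2-c_0\}$.

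By Lemma 2.2.3, $x_1\geq c$ on the part of $\Gamma_0$ outside this strip, so that $\tau\leq C$ there. By (2.16), $\tau$ is non-decreasing in $\psi$. Outside the strip we therefore have $x_1/|x|=\mathrm{sech}\,\tau\cos\varphi\geq c$. □

**4.3 - Compactness.** It remains to control $u$ and its gradient outside the strip.

**Proof of Theorem 4.1.1:** Consider a sequence $(a_j,u_j)$ in $\mathcal{C}$ with $a_j$ convergent. For $\delta>0$, denote $\Sigma_j^\delta:=\Sigma_j\cap\{x_1>\delta\}$. Since $\Delta_ax_1\geq0$, each component of this set meets $\Gamma_0$. By Lemma 2.2.3, it is therefore connected.

By Lemma 4.1.3 and (4.2), $\Sigma_j^{\delta/2}$ has bounded curvature and area, so $\Sigma_j^\delta$ is covered by a bounded number of small intrinsic discs. A subsequence of $\Sigma_j\cap\{x_1>0\}$, based at $\Gamma_0\cap\Gamma_2$, thus converges smoothly to a connected, immersed solution $N$ of (2.1). Moreover, every sequence of points with $x_1\geq\delta$ subconverges to a point of $N$.

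On $N$, the functions $\zeta$, $1-|x|^2$, $r_1$ and $x_3$ are non-negative. None vanishes identically: $r_1=1$ at the base point, and for the others we apply Lemma 4.2.3 and (2.16) at the two ends of $\{\varphi=\pi/2-c_0\}$. By the strong maximum principle, $\zeta$ and $1-|x|^2$ are positive away from $\Gamma_0$. By Lemma 4.1.2, $\Gamma_0$ does not meet $\Gamma_3$ in $N$. Hopf's lemma and the Robin condition then show that $r_1$ and $x_3$ are positive on $\Gamma_0$.

Hence $(s,\tau)\neq0$ and, by (2.16), $W>0$ throughout $N$. Along the subsequence, it follows that $|u_j|+|Du_j|$ is bounded on $\Sigma_j^\delta$, and that $\zeta$ has a positive lower bound on $\Sigma_j^\delta\cap\{|x|\leq1/2\}$.

Now choose $\epsilon<1/2$ such that $|x|>\epsilon$ on the strip of Lemma 4.2.3. On $\Sigma_j\cap\{|x|=\epsilon\}$ we have $x_1\geq c\epsilon$, so that $\zeta\geq c'>0$ there, independently of $j$. Since $\Delta_a\zeta\leq0$, we get $|x|\geq\zeta\geq c'$ on $\Sigma_j\cap\{|x|\leq\epsilon\}$. The complement of the strip therefore lies in $\Sigma_j^\delta$ for a fixed $\delta$.

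Thus $u_j$, $Du_j$ and $A$ are bounded over the whole of $R$, and $(u_j)$ is bounded in $C^2$. By Theorem A.0.1, it is bounded in $X$. Along a further subsequence, the coefficients of (2.3) converge in $C^\alpha$. Applying Theorem A.0.1 to $u_i-u_j$ shows that this subsequence is Cauchy in $X$. □

## 5 - The global branches.

**5.1 - Continuation in the dimension.** We use McGrath's theorem (Corollary 1 of [12]): an embedded free boundary minimal annulus in $B^3$ which is symmetric about the coordinate planes is congruent to the critical catenoid.

When $a=0$, reflecting $\Sigma$ in the coordinate planes gives such an annulus. The barycentres of its boundary components lie on the $x_3$-axis, which is therefore its axis of revolution. Hence $r\equiv0$, and $Z_k$ contains no point with $a=0$.

**Theorem 5.1.1**

*If $\Lambda(\bar a+2,2k)<1$, then $Z_k$ contains a point with $a=\bar a$.*

**Proof:** By Theorem III, $a_k$ exists and lies in $]0,\bar a[$. Suppose that the result is false. By Theorems 3.2.1 and 4.1.1, the set
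$$K:=(Z_k\cap\{0<a<\bar a\})\cup\{p_k\}$$
is then compact. Fix a small $\epsilon>0$, and let $K'$ be the compact set obtained by removing $\{p(\epsilon')\ |\ 0\leq\epsilon'<\epsilon\}$ from $K$. Near each of its points other than $p(\epsilon)$, $K'$ coincides with $F^{-1}(0)$.

Let $U_0$ be a small neighbourhood of $p(\epsilon)$ on which $(F,\ell)$ is a chart. Let $U_1$ be a neighbourhood of $K'\setminus U_0$ whose closure meets $F^{-1}(0)$ only in $K'\setminus\{p(\epsilon)\}$. Denote
$$U:=U_1\cup(U_0\cap\{\ell>\epsilon\}).$$
The only zero of $F$ on $\partial U$ is $p(\epsilon)$.

The map $F$ is smooth and Fredholm of index $1$. By [18], such a map is locally proper and, locally, its regular values form an open dense set. Shrinking $U$, we may suppose that both properties hold over $\overline U$. Let $y$ be a sufficiently small regular value. By properness, $F^{-1}(y)$ meets $\partial U$ only near $p(\epsilon)$. In the chart $(F,\ell)$, it does so exactly once. Thus $F^{-1}(y)\cap\overline U$ is a compact one-dimensional manifold with exactly one boundary point, which is impossible. □

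**5.2 - Integer dimensions.** Let $n$ and $k$ be as in Theorem II. Choose $(n-2,u)\in Z_k$ and define $M_{n,k}:=M(\Sigma)$. By Section 2.1, this is a smooth, embedded, $G$-invariant, free boundary minimal hypersurface diffeomorphic to $S^{n-1}\times[0,1]$. The following two lemmas complete the proof of Theorem II.

**Lemma 5.2.1**

*$M_{n,k}$ is congruent neither to $M_n$ nor to any $M_{n,l}$ with $l\neq k$.*

**Proof:** Consider the decomposition
$$\mathfrak{so}(n+1)=\mathfrak{so}(n-1)\oplus(\mathbb{R}^{n-1}\wedge e_2)\oplus(\mathbb{R}^{n-1}\wedge e_3)\oplus\mathbb{R}(e_2\wedge e_3).$$
The group $\mathbb{Z}_2\times\mathbb{Z}_2$ acts on the summands by distinct characters, and the last three are irreducible under $G$. None of these three is tangent to $M_{n,k}$, since $r$, $r_1$ and $r_2$ are non-trivial. The symmetry algebra of $M_{n,k}$ is thus exactly $\mathfrak{so}(n-1)$, whereas that of $M_n$ is $\mathfrak{so}(n)$.

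A congruence from $M_{n,k}$ to $M_{n,l}$ fixes the origin and normalises $\mathfrak{so}(n-1)$, so it preserves the $(x_2,x_3)$-plane. It also preserves the $x_3$-axis, which is the line through the barycentres of the two boundary components. It therefore belongs to $G$, so that $M_{n,k}=M_{n,l}$ and $k=l$. □

**Lemma 5.2.2**

$$\sigma_1(M_{n,k})=1.$$

**Proof:** The coordinate functions are Steklov eigenfunctions with eigenvalue $1$. Suppose that some $\sigma\in\,]0,1[$ is also an eigenvalue. We may take an eigenfunction of the form $v\,Y(z/|z|)$, where $Y$ is a spherical harmonic of order $l$ on $S^{n-2}$, and $v$ is even or odd in each of $x_2$ and $x_3$. Then
$$\int_\Sigma\Big(|\nabla v|^2+\frac{l(l+a-1)}{x_1^2}v^2\Big)d\mu=\sigma\int_{\Gamma_0}v^2d\mu.$$
If $l\geq1$, or if $v$ is odd in $x_2$ or $x_3$, this contradicts Lemma 2.2.1 with $h=x_1$, $x_2$ or $x_3$ respectively.

In the remaining case, $v$ has zero mean over $\Gamma_0$, and so has at least two nodal domains. Its restriction to each of them satisfies the same identity. Each therefore meets $\Gamma_0$ and, by Lemma 2.2.1, also meets $\Gamma_2$ and $\Gamma_3$. Choose cross-cuts in two of them. The domain whose cross-cut is nearer to $\Gamma_1$ cannot reach $\Gamma_2$, which is a contradiction. □

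## A - Schauder estimates at the axis.

We use the coordinates $(\xi,\psi)$ on $R$, where $\xi=\pi/2-\varphi$. Consider an operator
$$\mathcal{P}w:=g^{ij}w_{ij}+b\,\frac{w_\xi}{\xi},$$
where $g^{ij},b\in C^\alpha$, $(g^{ij})$ is uniformly elliptic, $g^{12}=0$ along $\partial R$, and $b\geq0$. Estimates of the following kind are known (c.f. [20] for equations in divergence form). Since we need uniformity as $b\to0$, we give a proof, using Simon's scaling method [17] and Brandt's reflection argument [2].

**Theorem A.0.1**

*For all $w\in X$,*
$$\|w\|_{C^{2,\alpha}}\leq C(\|\mathcal{P}w\|_{C^\alpha}+\|w\|_{C^0}),$$
*where $C$ depends only on $\alpha$, the ellipticity, and the $C^\alpha$ norms of the coefficients. The corresponding local estimates also hold. Furthermore, $\mathcal{P}:X\to C^\alpha(R)$ is Fredholm of index zero, and remains so after adding lower-order terms with $C^\alpha$ coefficients.*

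**Proof:** Reflect $w$ evenly across the sides. As $g^{12}$ vanishes there, the reflected principal coefficients are Hölder continuous, and only the points of $\{\xi=0\}$ need attention. Since
$$\frac{w_\xi}{\xi}=\int_0^1w_{\xi\xi}(\theta\xi,\psi)d\theta,$$
the usual freezing of coefficients reduces the estimate to
$$[D^2w]_\alpha\leq C[\mathcal{P}_bw]_\alpha,\qquad\mathcal{P}_b:=\Delta+b\xi^{-1}\partial_\xi.\tag{A.1}$$
Here $b\geq0$ is a constant in a bounded set, and $w$ is defined on $\mathbb{R}^2$, even in $\xi$, with $[D^2w]_\alpha<\infty$.

We first show that, if $\mathcal{P}_bw=0$, then $D^2w$ is constant. Let $v$ be a second difference of $w$ in the $\psi$ direction. It is a solution growing at most like the power $\alpha$ of the distance. Given $\psi_0$, the solution $v(\xi,\psi_0+\psi)-v(\xi,\psi_0-\psi)$ vanishes on $\{\psi=0\}$. On $[-\rho,\rho]\times[0,\rho]$, the maximum principle bounds its absolute value by the strict supersolution
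$$C\rho^{\alpha-2}\big(\xi^2+(2+b)\psi(2\rho-\psi)\big).$$
The maximum principle is valid across $\{\xi=0\}$ because $\xi^{-1}\partial_\xi$ acts there as $\partial_\xi^2$ on even functions. Letting $\rho\to\infty$, we see that $v$ depends only on $\xi$. Then $(\xi^bv')'=0$, so $v$ is constant. Hence $w=c\psi^2+\psi w_1(\xi)+w_0(\xi)$, and the equation forces $w_1$ to be constant and $w_0$ to be quadratic.

Now suppose that (A.1) fails. After rescaling, there are $w_j$, $b_j$ and points $p_j$, $q_j$ at unit distance such that
$$[D^2w_j]_\alpha=1,\qquad[\mathcal{P}_{b_j}w_j]_\alpha\to0,\qquad|D^2w_j(p_j)-D^2w_j(q_j)|\geq1/2.$$
If $\xi(p_j)$ is bounded, subtract the second-order Taylor polynomial at the nearest point of the axis. This polynomial is even, and its image under $\mathcal{P}_{b_j}$ is constant. In the limit we obtain a solution of $\mathcal{P}_bw=0$ with non-constant Hessian, which we have just excluded.

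If $|\xi(p_j)|\to\infty$, subtract the Taylor polynomial at $p_j$. The gradient of $\xi^{-1}\partial_\xi w_j$ is $\mathrm{O}(|\xi|^{\alpha-1})$, so the limit is harmonic. Its Hessian is non-constant and grows sublinearly, contradicting Liouville's theorem. This proves the estimate.

Finally, the estimate holds along the segment of operators joining $\mathcal{P}$ to $\Delta-1$. These operators are therefore semi-Fredholm of constant index. Since $\Delta-1:X\to C^\alpha(R)$ is an isomorphism, by reflection, this index is zero. Lower-order terms are compact perturbations. □

## B - Bibliography.

[1] Bettiol R. G., Piccione P., Nonplanar minimal spheres in ellipsoids of revolution, arXiv:2111.14995.

[2] Brandt A., Interior estimates for second-order elliptic differential (or finite-difference) equations via the maximum principle, *Israel J. Math.* **7** (1969).

[3] Choe J., Soret M., First eigenvalue of symmetric minimal surfaces in $S^3$, *Indiana Univ. Math. J.* **58** (2009).

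[4] Crandall M. G., Rabinowitz P. H., Bifurcation from simple eigenvalues, *J. Funct. Anal.* **8** (1971).

[5] Fernández I., Hauswirth L., Mira P., Free boundary minimal annuli immersed in the unit ball, *Arch. Ration. Mech. Anal.* **247** (2023).

[6] Fraser A., Li M., Compactness of the space of embedded minimal surfaces with free boundary in three-manifolds with nonnegative Ricci curvature and convex boundary, *J. Differential Geom.* **96** (2014).

[7] Fraser A., Schoen R., Sharp eigenvalue bounds and minimal surfaces in the ball, *Invent. Math.* **203** (2016).

[8] Freidin B., Gulian M., McGrath P., Free boundary minimal surfaces in the unit ball with low cohomogeneity, *Proc. Amer. Math. Soc.* **145** (2017).

[9] Hsiang W.-Y., Minimal cones and the spherical Bernstein problem, I, *Ann. of Math.* **118** (1983).

[10] Hsiang W.-Y., Lawson H. B., Minimal submanifolds of low cohomogeneity, *J. Differential Geom.* **5** (1971).

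[11] Kusner R., McGrath P., On Steklov eigenspaces for free boundary minimal surfaces in the unit ball, *Amer. J. Math.* **146** (2024).

[12] McGrath P., A characterization of the critical catenoid, *Indiana Univ. Math. J.* **67** (2018), arXiv:1603.04114.

[13] Osserman R., *A survey of minimal surfaces*, Dover, 1986.

[14] Parise D., Zhu J. J., Uniqueness of free boundary minimal annuli, arXiv:2609.17512.

[15] Rabinowitz P. H., Some global results for nonlinear eigenvalue problems, *J. Funct. Anal.* **7** (1971).

[16] Santos R., Conformally flat free boundary minimal hypersurfaces in the ball, arXiv:2610.11779.

[17] Simon L., Schauder estimates by scaling, *Calc. Var. Partial Differential Equations* **5** (1997).

[18] Smale S., An infinite dimensional version of Sard's theorem, *Amer. J. Math.* **87** (1965).

[19] Smith G., Stern A., Tran H., Zhou D., On the Morse index of higher-dimensional free boundary minimal catenoids, arXiv version of September 2017.

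[20] Terracini S., Tortone G., Vita S., Higher order boundary Harnack principle via degenerate equations, *Arch. Ration. Mech. Anal.* **248** (2024).
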